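\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{hypo}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathscr L}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Polynomial decay for damped hypoelliptic waves:\\ geometric control and arbitrary damping}
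\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\LL$ be a smooth sum of squares on a compact manifold, with symplectic characteristic cone; every contact sub-Laplacian is of this kind. We prove a geometric control theorem for $\LL$. If the damping meets all normal geodesics and all \emph{drift curves}, damped waves decay at the optimal rate $1/t$, provided that no eigenfunction (out of finitely many candidates) escapes the damping. The same condition gives the observability of the Schr\"odinger equation. In contact dimension three and on strictly pseudoconvex CR manifolds, the drift curves are the Reeb orbits and the observability time is sharp. We then show that on contact manifolds a small random change of the density makes the decay polynomial for an \emph{arbitrary} open damping region. No analyticity is used.
\end{abstract}

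\section{Introduction and statements}
\subsection{Damped hypoelliptic equations and geometric control}

Let $\M$ be a closed connected manifold of dimension $d$, with a smooth positive density $ds$ and smooth real vector fields $X_1,\dots,X_m$. Set $\LL=\sum_iX_i^*X_i$, $Xu=(X_1u,\dots,X_mu)$ and $\HH^1=D(\LL^{1/2})$. The norms of $L^2(\M)$ and $L^2(\omega)$ are written $\|\cdot\|$ and $\|\cdot\|_\omega$. For $b\geq0$, the damped wave equation and its energy are
\begin{equation}\label{e:wave}
(\partial_t^2+\LL+b\partial_t)u=0,\quad (u,\partial_tu)|_{t=0}=U_0,\qquad \En(u)=\tfrac12\big(\|Xu\|^2+\|\partial_tu\|^2\big).
\end{equation}
We denote by $\A$ the generator of the corresponding bounded semigroup on $\HH=\HH^1\times L^2$.

For analytic coefficients satisfying H\"ormander's condition at step $k$, Laurent and L\'eautaud \cite{LL20} proved that
$\En(u(t))^{1/2}\leq C\log(2+t)^{-1/k}\|\A U_0\|_\HH$
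as soon as $b$ is bounded below on some open set. This extends Lebeau's theorem \cite{Le96}, and the rate is attained on Grushin-type examples. Their work leaves two questions open. Which geometric condition, replacing that of \cite{RT74,BLR92}, produces a faster decay, and at what rate? What can be said without analyticity, when even qualitative unique continuation may fail \cite{Ba86}? We address both questions for the following class.

Let $h_i(x,\xi)=\langle\xi,X_i(x)\rangle$, $h=(h_1,\dots,h_m)$, $p=|h|^2$ and $\Sigma=\{h=0\}\subset T^*\M\setminus0$.

\begin{hypo}\label{h:S}
The cone $\Sigma$ is a nonempty symplectic submanifold, and the $dh_i$ span its conormal bundle.
\end{hypo}

This assumption is in force throughout. It holds when the $X_i$ span a \emph{fat} distribution $D$, that is, one of constant rank less than $d$ such that $(Y,Z)\mapsto\langle\xi,[Y,Z]\rangle$ is nondegenerate on $D_x$ for all $\xi\in D_x^\perp\setminus0$. Contact distributions are the fat distributions of corank one. It also holds for the Grushin operator $-\partial_x^2-\sin^2(x)\partial_y^2$ on the torus. It implies H\"ormander's condition at step two, whence (see \cite{RS76,LL17})
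\begin{equation}\label{e:sub}
\|u\|_{H^{1/2}}\leq C(\|Xu\|+\|u\|),\qquad \|u\|_{H^{j+1}}\leq C_j(\|\LL u\|_{H^j}+\|u\|),\quad j\geq0 .
\end{equation}

Let $J$ be the antisymmetric matrix $J_{ij}=\{h_i,h_j\}$. On $\Sigma$, its range is that of $dh$ and has locally constant dimension. We write $J^{-1}$ for its inverse on this range, extended by zero, and set
$$|J|=(-J^2)^{1/2},\qquad \tau=\tfrac12\tr|J| .$$
The function $\tau$ is smooth, positive and homogeneous of degree one on $\Sigma$. A real symmetric matrix $P$ is \emph{adapted} at a point of $\Sigma$ if $PJ=JP$ and $\ran P\subset\ran J$. To such a matrix we attach the tangent vector
$$v_P=\sum_{i,j}(PJ^{-1})_{ji}\,H^\Sigma_{J_{ij}},$$
where $H^\Sigma_f$ is the Hamiltonian field of $f$ on the symplectic manifold $\Sigma$.

\begin{definition}
A \emph{drift curve} is an absolutely continuous curve in $\Sigma$ whose velocity is, at almost every time, of the form $v_P$ with $P$ adapted, $P\geq0$ and $\tr P=\tau$.
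\end{definition}

These velocities are invariant under dilations of $\xi$, and satisfy $\langle\xi,\dot x\rangle=\tau>0$ by Euler's identity. Differentiating $\tr|J|$ gives $H^\Sigma_\tau=v_{|J|/2}$, so the orbits of $H^\Sigma_\tau$ are drift curves.

We call $\LL$ \emph{isotropic} if $J^2$ is scalar on $\ran J$ at each point of $\Sigma$. Differentiating this relation gives $\tr(PJ^{-1}dJ)=\tr(P)\,d\tau/\tau$ for adapted $P$, so there are then no other drift curves. Isotropic examples are all contact sub-Laplacians in dimension three, the sub-Laplacians of strictly pseudoconvex CR manifolds of any dimension $2n+1$, those of H-type quotients, and the Grushin operator. In the first two cases the drift curves are the Reeb orbits, traveled at speed $1$ and $n$ respectively.

For $\omega\subset\M$ open, let $T(\omega)\in[0,\infty]$ be the supremum of the durations of drift curves whose projection avoids $\omega$. For $K\subset \M$ closed, let $T_0(K)$ be the same supremum over the orbits of $H_\tau^\Sigma$ that avoid $K$. Normal geodesics are the projections of the complete orbits of $H_p$ in $\{p>0\}$.

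\begin{definition}
The open set $\omega$ satisfies the \emph{geometric control condition} (GCC) if it meets every normal geodesic and $T(\omega)<\infty$.
\end{definition}

Finally, $\mathcal N(\omega)$ denotes the span of the eigenfunctions of $\LL$ that vanish on $\omega$.

\begin{theorem}[Decay rate under geometric control]\label{t:wave}
Let $b\in C^2(\M)$, $b\geq0$.
\begin{enumerate}
\item If $\omega=\{b>0\}$ satisfies GCC and $\mathcal N(\omega)=\{0\}$, then for all $U_0\in D(\A)$ and $t\geq0$,
$$\En(u(t))^{1/2}\leq\frac{C}{1+t}\|\A U_0\|_\HH .$$
\item If $\En(u(t))^{1/2}\leq f(t)\|\A U_0\|_\HH$ for all $U_0\in D(\A)$, then $\liminf_{t\to\infty}tf(t)\geq T_0(\supp b)$.
\end{enumerate}
\end{theorem}

In the fat case, the rate $1/t$ therefore cannot be improved as soon as $b$ vanishes on an open set. In the isotropic case, it fails as soon as one drift curve stays outside $\supp b$.

\begin{theorem}[Observability of the Schr\"odinger equation]\label{t:schro}
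Let $\omega$ be open.
\begin{enumerate}
\item If $\omega$ satisfies GCC, then $\dim\mathcal N(\omega)<\infty$, and for every $T>T(\omega)$,
\begin{equation}\label{e:obs}
\|u_0\|^2\leq C\int_0^T\|e^{-it\LL}u_0\|_\omega^2\,dt\qquad\text{for all }u_0\perp\mathcal N(\omega).
\end{equation}
\item If $T<T_0(\overline\omega)$, this inequality fails on every closed subspace of finite codimension.
\end{enumerate}
\end{theorem}

For isotropic $\LL$, the two thresholds differ only by the passage from $\omega$ to $\overline\omega$. For analytic coefficients, $\mathcal N(\omega)=\{0\}$ by Bony's theorem \cite{Bo69}.

Without GCC the decay can be logarithmic. This happens on a Heisenberg nilmanifold when $\supp b$ misses a fiber, since theta functions concentrate exponentially on that fiber. Our last theorem shows that this behavior is unstable.

\begin{theorem}[Decay for arbitrary damping]\label{t:random}
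Assume that the $X_i$ span a fat distribution. Let $\omega$ be any nonempty open set, and let $r\geq4d+1$ be an integer. There are a number $N$ and a centered Gaussian measure $\PP$ on $C^r(\M;\R)$, with full support, such that for $\PP$-almost every $V$ the following holds.
\begin{enumerate}
\item No eigenfunction of $\LL+V$ vanishes on $\omega$, and for all large $\lambda$ and all $u\in D(\LL)$,
\begin{equation}\label{e:hautus}
\|u\|\leq C\lambda^N\big(\|u\|_\omega+\|(\LL+V-\lambda^2)u\|\big).
\end{equation}
\item Let $\varphi_0$ be the normalized positive ground state of $\LL+V$, and form $\sum X_i^*X_i$ with the density $\varphi_0^2\,ds$. For every nonnegative $b\in L^\infty$ with a positive lower bound on $\omega$, the solutions of \eqref{e:wave} for this operator satisfy
$\En(u(t))^{1/2}\leq C(1+t)^{-1/(2N+2)}\|\A U_0\|_\HH$.
\end{enumerate}
In particular, for any finite $r'$, polynomial decay holds for densities arbitrarily close to $ds$ in $C^{r'}$.
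\end{theorem}

\paragraph{Earlier work.}
The role of a slow vertical propagation in observability was found by Burq and Sun \cite{BS22} for the Grushin operator, and developed by Letrouit and Sun \cite{LS23}. Fermanian Kammerer and Letrouit \cite{FKL21} obtained the analogue of Theorem~\ref{t:schro} on quotients of H-type groups, using representation theory. Arnaiz and Sun \cite{AS23} proved sharp damped resolvent estimates for the Baouendi--Grushin operator on the torus, and the rate $1/t$ appears there. In contact dimension three, the role of the Reeb flow goes back to Melrose \cite{Me85}, and the invariance of quantum limits is due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT18}; see also \cite{AR24}. Letrouit \cite{Let23} used spiraling geodesics to disprove uniform decay. Theorems~\ref{t:wave} and~\ref{t:schro} need no group structure or normal form, and allow any dimension, any corank and any crossings of the eigenvalues of $J$. Note that the abstract passage from \eqref{e:obs} to damped waves \cite{AL14} would give only $t^{-1/2}$.

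Theorem~\ref{t:random} can be seen as a quantitative form of generic spectral results in the spirit of Uhlenbeck \cite{Uh76}. Our level spacing estimate adapts the rank-one interlacing idea from the theory of Minami estimates \cite{Mi96,CGK09}; see \cite{DE21} for the difficulties in the continuum. Unlike the polynomial bounds for most frequencies of \cite{LSW21}, estimate \eqref{e:hautus} holds at all large frequencies, which is what decay requires.

\paragraph{What is not proved.}
We do not treat step $k\geq3$, nor degenerate structures of step two. The condition on normal geodesics is not claimed to be necessary. For anisotropic $\LL$, a gap between $T$ and $T_0$ may remain. In Theorem~\ref{t:random} the perturbation has finite regularity, and $N$ is not optimized.

\subsection{From defect measures to resolvent estimates}

Fix a Riemannian metric with volume $ds$. Let $S^*\M$ be its unit cosphere bundle, and set $S\Sigma=\Sigma\cap S^*\M$. Symbols are real, smooth and positively homogeneous. A symbol $a$ of degree one is \emph{admissible} if $H_a$ is tangent to $\Sigma$. Equivalently,
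$$\{h_i,a\}=\sum_jB^a_{ij}h_j$$
for a matrix $B^a$ of symbols of degree zero. A \emph{relation} is a vector $c$ of symbols of degree zero with $c\cdot h\equiv0$.

\begin{definition}
A \emph{transport pair} on an open interval $I$ consists of a Radon measure $S$ on $I\times S^*\M$, with values in real symmetric matrices, and a Radon measure $\nu\geq0$ carried by $I\times S\Sigma$, such that:
\begin{itemize}
\item[(T1)] $S\pm\frac i2J\nu\geq0$, and $Sc=0$ for every relation $c$;
\item[(T2)] $\int\partial_ta\,d\nu+2\int\tr(B^a\,dS)=0$ for every admissible $a$ depending smoothly on $t$, with compact support in $I$.
\end{itemize}
Its \emph{mass} is $\mm=\tr S$. A measure $S$ on $S^*\M$ is a \emph{stationary state} if $(dt\otimes S,0)$ is a transport pair on $\R$. An open subset of $\M$ is \emph{controlling} if no nonzero stationary state vanishes over it.
\end{definition}

By (T1), the choice of $B^a$ is irrelevant. Stationary states of total mass one form a weakly compact set. The proofs go through three statements.

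\begin{proposition}\label{p:prop}
Let $(S,\nu)$ be a transport pair on $I$.
\begin{enumerate}
\item[(a)] Off $S\Sigma$, the measure $\mm$ is invariant under the flow of $H_{\sqrt p}$, acting at fixed $t$.
\item[(b)] If $\mm$ is carried by $I\times S\Sigma$, then from each point of $\supp\mm$ starts a curve $(t(s),\rho(s))$, $s\geq0$, in $\supp\mm$, where $0\leq\dot t\leq1$ and $\rho$ is a drift curve modulo dilations. It continues as long as $t(s)\in I$.
\end{enumerate}
In particular, an open set satisfying GCC is controlling.
\end{proposition}

\begin{proposition}\label{p:res}
Let $\omega$ be controlling, and let $b\in C^2$ be nonnegative, possibly zero. There are no sequences $\lambda_n\to\infty$, $V_n$ real and bounded in $C^1$, and $u_n\in D(\LL)$ with $\|u_n\|=1$, such that
$$\|(\LL+V_n-\lambda_n^2+i\lambda_nb)u_n\|\to0,\qquad u_n\to0\ \text{ in }L^2_{\rm loc}(\omega).$$
\end{proposition}

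\begin{proposition}\label{p:two}
In the fat case, let $\omega$ be open and nonempty. There is a compact set $Z$, whose complement $\Omega$ is connected and meets $\omega$, and there are controlling open sets $Z'\Subset\operatorname{int}Z$ and $\Omega'\Subset\Omega$.
\end{proposition}

The last proposition is the key to Theorem~\ref{t:random}. A rougher random field on $Z$ separates the eigenvalues. A much smoother one scatters each eigenfunction into waves that travel in $\Omega$ towards $\omega$. These waves never meet the rougher field, so they are known to a precision far below the eigenvalue gaps. This takes the place of unique continuation.

\section{Proofs}
\subsection{From admissible multipliers to propagation: Proof of Proposition~\ref{p:prop}}

For any symbol $\tilde a$ of degree one, the vector $\{h,\tilde a\}=-dh(H_{\tilde a})$ lies in $\ran J$ on $\Sigma$. Therefore
\begin{equation}\label{e:ext}
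a=\tilde a-y\cdot h,\qquad\text{where } y=J^{-1}\{h,\tilde a\}\text{ on }\Sigma,
\end{equation}
is admissible and equals $\tilde a$ on $\Sigma$. The extension of $y$ can be supported in any conic neighborhood of the support of $\{h,\tilde a\}|_\Sigma$.

\begin{lemma}\label{l:alg}
If $a$ is admissible and $P$ is adapted, then $2\tr(B^aP)=v_Pa$. For a transport pair, the density $dS/d\mm$ is adapted $\mm$-almost everywhere on $I\times S\Sigma$, and $S\geq\frac12|J|\nu$.
\end{lemma}

\begin{proof}
The Jacobi identity gives $\{J,a\}=B^aJ+J(B^a)^T$ on $\Sigma$. Multiplying by $PJ^{-1}$ and taking the trace, we find $\tr(PJ^{-1}\{J,a\})=2\tr(B^aP)$. Since $H_a$ is tangent to $\Sigma$, the brackets $\{J_{ij},a\}$ may be computed on $\Sigma$, and the left side is $v_Pa$.

Near a point of $\Sigma$, choose a maximal family of the $h_i$ with independent differentials. It defines $\Sigma$ locally, so the other $h_i$ are smooth combinations of its members. The resulting relations span $(\ran J)^\perp$. By (T1), the range of $dS/d\mm$ lies in $\ran J$.

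Next, let $q$ be a symmetric matrix of symbols of degree $-1$, compactly supported in time, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. The symbol $a_\eps=\chi(\eps^{-2}|h|^2/|\xi|^2)\,h^Tqh$ is admissible and vanishes on $\Sigma$. We can choose $B^{a_\eps}$ bounded uniformly in $\eps$, supported in $\{|h|\leq C\eps|\xi|\}$, and equal to $2Jq$ on $\Sigma$. Letting $\eps\to0$ in (T2) gives $\int_{I\times S\Sigma}\tr(Jq\,dS)=0$. As $q$ is arbitrary, $SJ=JS$ on $I\times S\Sigma$. Thus $S$ preserves the eigenspaces of $iJ$, and (T1) yields $S\geq\frac12|J|\nu$.
\end{proof}

This argument is local. It applies over any open subset of $\M$ on which (T2) is known.

\begin{proof}[Proof of Proposition~\ref{p:prop}]
Off $\Sigma$, relations span $h^\perp$, so $S=p^{-1}hh^T\mm$. Any symbol supported off $\Sigma$ is admissible. Taking $a=\sqrt p\,\tilde a$ with $\tilde a$ of degree zero, (T2) becomes $\int H_{\sqrt p}\tilde a\,d\mm=0$. The flow of $H_{\sqrt p}$ is complete off $\Sigma$, since it preserves $p$ and satisfies $|\dot\xi|\leq C|\xi|$. This proves (a).

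For (b), Lemma~\ref{l:alg} allows us to write $S=\tau^{-1}P\mm$ and $\tau\nu=\vartheta\mm$, with $P\geq0$ adapted, $\tr P=\tau$ and $0\leq\vartheta\leq1$. Given $\tilde a\in C_c^\infty(I\times S\Sigma)$, apply (T2) to an admissible extension of $\tau\tilde a$. We obtain
\begin{equation}\label{e:transp}
\int(Y\tilde a+g\tilde a)\,d\mm=0,\qquad Y=\vartheta\partial_t+v_P,\quad g=\tau^{-1}v_P\tau .
\end{equation}
By density this holds for $\tilde a\in C^1_c$. The function $g$ is bounded. Let $\mathcal Y(z)$ be the set of all vectors $Y$ of this form at $z\in I\times S\Sigma$. It is nonempty, compact and convex, and it depends upper semicontinuously on $z$.

Suppose that a smooth function $\phi$, restricted to $\supp\mm$, has a strict local maximum equal to $0$ at $z_0$. We claim that $Y\phi\leq0$ for some $Y\in\mathcal Y(z_0)$. Otherwise $Y\phi\geq c>0$ for all $Y\in\mathcal Y(z)$ and all $z$ near $z_0$. Insert $\tilde a=(\phi+\eps)_+^2$, cut off outside a small neighborhood of $z_0$, in \eqref{e:transp}. For small $\eps$, the integrand on $\supp\mm$ is $(\phi+\eps)_+\big(2Y\phi+g(\phi+\eps)\big)$. It is nonnegative, and positive near $z_0$, which is a contradiction.

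We now use the weak invariance theorem \cite[Chapter~4, Theorem~2.10]{CLSW}, in local charts. It states the following for an upper semicontinuous differential inclusion with nonempty compact convex values. If, for each proximal normal $n$ to a closed set, some allowed velocity $Y$ satisfies $\langle n,Y\rangle\leq0$, then from each point of the set starts a solution that remains in it. The claim is this hypothesis, and (b) follows.

Finally, consider a stationary state vanishing over a set $\omega$ with GCC. By (a) it is carried by $S\Sigma$. If it were nonzero, (b) would give an infinite drift curve avoiding $\omega$.
\end{proof}

\subsection{The damped wave equation: Proof of Proposition~\ref{p:res} and Theorem~\ref{t:wave}.1}

For admissible $a$, let $A$ be a formally selfadjoint pseudodifferential operator with principal symbol $a$. Then $[X_i,A]=-i\sum_j\mathsf B_{ij}X_j$ modulo operators of order zero, where $\mathsf B_{ij}$ has principal symbol $B^a_{ij}$. Hence
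\begin{equation}\label{e:comm}
\mathcal C_A(w):=\langle i[\LL,A]w,w\rangle=2\re\sum_{i,j}\langle\mathsf B_{ij}X_jw,X_iw\rangle+O(\|w\|\,\|Xw\|),
\end{equation}
and $\mathcal C_A$ extends continuously to $\HH^1$.

\begin{lemma}\label{l:meas}
Let $w_n\in C(I;\HH^1)$, with $\sup_t\|Xw_n\|$ bounded and $\sup_t\|w_n\|\to0$. After extraction, there is a pair $(S,\nu)$ satisfying {\rm(T1)}, with $\nu$ carried by $I\times S\Sigma$, such that
$$\int\|\chi Xw_n\|^2dt\to\int\chi^2d\mm,\qquad \int\langle Aw_n,w_n\rangle dt\to\int a\,d\nu,\qquad \int\mathcal C_A(w_n)dt\to2\int\tr(B^adS)$$
for all real $\chi\in C_c^\infty(I\times\M)$ and all $a$ as in {\rm(T2)}.
\end{lemma}

\begin{proof}
By \eqref{e:sub}, both $Xw_n$ and $\langle D\rangle^{1/2}w_n$ are bounded in $L^2$, and they tend to zero in $H^{-1}$, uniformly in $t$. Let $\mu$ and $\nu$ be their microlocal defect measures \cite{Ge91}, with $t$ as a parameter. Thus $\mu$ is Hermitian and nonnegative, and $\int\langle QX_jw_n,X_iw_n\rangle dt\to\int q\,d\mu_{ij}$ for $Q$ of order zero with principal symbol $q$. Set $S=\re\mu$. The three limits follow, the last one by \eqref{e:comm}.

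Off $\Sigma$, the sequence $w_n$ is microlocally bounded in $H^1$, so $\nu$ vanishes there. If $c$ is a relation, then $\sum\operatorname{Op}(c_i)X_i$ has order zero, whence $\mu c=0$. Finally,
$$\langle QX_jw,X_iw\rangle-\langle QX_iw,X_jw\rangle=-\langle Q[X_i,X_j]w,w\rangle+O(\|w\|\,\|Xw\|),$$
and $[X_i,X_j]$ has principal symbol $iJ_{ij}$. So $\mu=S-\frac i2J\nu$, and (T1) follows from $\mu\geq0$ and $\overline\mu\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:res}]
Suppose that such sequences exist. We drop the index and write $f=(\LL+V-\lambda^2+i\lambda b)u$. Pairing with $u$ and using \eqref{e:sub}, we get
$$\|\sqrt b\,u\|=o(\lambda^{-1/2}),\qquad \|Xu\|^2=\lambda^2+O(1),\qquad \|u\|_{H^1}=O(\lambda^2).$$
Apply Lemma~\ref{l:meas} to the time-independent sequence $w=u/\lambda$. The limit has mass one at each time. It vanishes over $\omega$, because $\|\chi Xu\|^2=\lambda^2\|\chi u\|^2+O(\lambda)$ for $\chi\in C_c^\infty(\omega)$. We reach a contradiction if it is a stationary state, so it suffices to show that $\mathcal C_A(w)\to0$ for every admissible $a$.

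The equation gives
$$|\mathcal C_A(w)|\leq C\lambda^{-2}\big(\|f\|\,\|Au\|+|\langle[V,A]u,u\rangle|+\lambda|\langle bu,Au\rangle|\big).$$
The commutator of $A$ with a Lipschitz function is bounded on $L^2$, with norm controlled by the Lipschitz norm (Calder\'on's theorem, see \cite[\S3.6]{Ta91}). So the first two terms tend to zero.

For the third, let $\beta=(b+\lambda^{-2})^{1/2}$. Since $b\geq0$ is $C^2$, we have $|\nabla b|\leq C\sqrt b$, hence $|\nabla\beta|\leq C$ and $|\nabla^2\beta|\leq C\lambda$. It follows that
$$\|\LL(\beta u)\|\leq\lambda^2\|\beta u\|+O(\lambda)=o(\lambda^{3/2}).$$
By \eqref{e:sub} and Calder\'on's theorem, $\|\beta Au\|\leq C\|\beta u\|_{H^1}+C=o(\lambda^{3/2})$. Thus
$\lambda^{-1}|\langle bu,Au\rangle|\leq\lambda^{-1}\|\sqrt b\,u\|\,\|\beta Au\|\to0$.
\end{proof}

We recall how decay follows from a resolvent bound. Set $\mathcal P(\lambda)=\LL-\lambda^2+i\lambda b$. By \cite[Lemmas~4.2--4.6]{AL14} and the Borichev--Tomilov theorem \cite{BT10}, if $bv\neq0$ for every eigenfunction $v$ of $\LL$, then for $\alpha\geq0$,
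\begin{equation}\label{e:BT}
\|\mathcal P(\lambda)^{-1}\|\leq C\lambda^\alpha\ \text{ for large }\lambda\quad\Longrightarrow\quad\En(u(t))^{1/2}\leq C(1+t)^{-\frac1{\alpha+1}}\|\A U_0\|_\HH .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:wave}.1]
If $\|u_n\|=1$, $\lambda_n\to\infty$ and $\mathcal P(\lambda_n)u_n\to0$, then $\sqrt b\,u_n\to0$, so $u_n\to0$ in $L^2_{\rm loc}(\omega)$. Propositions~\ref{p:prop} and~\ref{p:res} exclude this. Hence \eqref{e:BT} applies with $\alpha=0$.
\end{proof}

\subsection{The Schr\"odinger equation: Proof of Theorem~\ref{t:schro}.1}

Let $u=e^{-it\LL}u_0$ with $\|u_0\|\leq C$, and set $w=(1+\LL)^{-1/2}u$. For real $\theta\in C_c^\infty(\R)$ and $\chi\in C^\infty(\M)$, we claim that
\begin{equation}\label{e:uw}
\int\theta^2\|\chi u\|^2dt=\int\theta^2\|\chi Xw\|^2dt+O(\|w(0)\|).
\end{equation}
Indeed, let $\Gamma$ be a real symbol of order $\frac12$ on $\R$, equal to $(1+\sigma)^{1/2}$ for $\sigma\geq0$, and write $\Gamma$ also for $\Gamma(i\partial_t)$. Then $u=\Gamma w$ and $\Gamma^2w=(1+\LL)w$. The commutators of $\Gamma$ and $\Gamma^2$ with $\theta$ have order at most zero, and their kernels decrease rapidly away from $(\supp\theta)^2$. They therefore map $L^\infty(\R;L^2)$ to $L^2(\R;L^2)$. Up to $O(\|w(0)\|)$, the left side of \eqref{e:uw} thus equals $\int\theta^2\langle(1+\LL)w,\chi^2w\rangle dt$. An integration by parts proves the claim.

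We now show that, for $T>T(\omega)$,
\begin{equation}\label{e:weak}
\|u_0\|^2\leq C\int_0^T\|u\|_\omega^2\,dt+C\|(1+\LL)^{-1/2}u_0\|^2 .
\end{equation}
If not, there is a sequence with $\|u_n(0)\|=1$ for which both terms on the right tend to zero. Apply Lemma~\ref{l:meas} to $w_n$ on $(0,T)$. The identity
$\frac d{dt}\langle Aw_n,w_n\rangle=\langle(\partial_tA)w_n,w_n\rangle+\mathcal C_A(w_n)$
shows that the limit is a transport pair. The time marginal of $\mm$ is $dt$, and $\mm$ vanishes over $\omega$ by \eqref{e:uw}. By Proposition~\ref{p:prop}(a), $\mm$ is carried by $(0,T)\times S\Sigma$.

Choose a point of $\supp\mm$ with $t<T-T(\omega)$. Since $\dot t\leq1$, Proposition~\ref{p:prop}(b) yields a drift curve that avoids $\omega$ for a duration greater than $T(\omega)$. This contradiction proves \eqref{e:weak}.

The end is the compactness-uniqueness argument of \cite{BLR92}. By \eqref{e:weak}, the data for which $u=0$ on $(0,T)\times\omega$ form a finite-dimensional space. Applying \eqref{e:weak} with a slightly smaller $T$ to difference quotients in time shows that this space is invariant under $\LL$. It is therefore $\mathcal N(\omega)$. On its orthogonal complement, the compact term in \eqref{e:weak} can be removed. \qed

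\subsection{Two disjoint controlling sets: Proof of Proposition~\ref{p:two}}

Call a compact subset of $\M$ \emph{$\delta$-fine} if it has finitely many components, each of diameter less than $\delta$. Such a set has a $\delta$-fine compact neighborhood with smooth boundary. Moreover, if $K$ is $\delta$-fine, so is $K\cup K'$ for every $\delta'$-fine set $K'$, provided that $\delta'$ is small enough in terms of $K$.

\medskip\noindent\emph{Step 1: for small $\delta$, the complement of a $\delta$-fine set is controlling.}
Suppose that a nonzero stationary state is carried over a $\delta$-fine set. Its restriction to one component is again stationary: given an admissible $a$, multiply it by a function equal to $1$ near that component and to $0$ near the others, and correct by \eqref{e:ext} away from the set. If this happened for arbitrarily small $\delta$, a weak limit would be a stationary state of mass one carried over a single point. By Proposition~\ref{p:prop}, its support would contain an orbit of $H_{\sqrt p}$ or a drift curve. Both satisfy $\langle\xi,\dot x\rangle>0$, which is a contradiction.

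\medskip\noindent\emph{Step 2: fine barriers.}
Consider either all drift curves defined on $[0,\infty)$, or all orbits of $H_{\sqrt p}$ issued from a compact subset of $S^*\M\setminus S\Sigma$. We claim that for each $\delta$, some $\delta$-fine set meets the projections of all these curves.

On a fixed initial time interval, the curves are uniformly Lipschitz in $S^*\M$, and $\langle\xi,\dot x\rangle$ is bounded below. Sorting them by their initial points, we get finitely many classes with the following property. In a suitable chart $(x_1,x')$, all curves of the class cross a fixed slab $\{0\leq x_1\leq c\}$ within a fixed compact set, with $\dot x_1\geq c$ and $|\dot x'|\leq C$. By the remark on unions, it suffices to treat one class.

Cover the relevant compact set of values of $x'$ by small open cubes $Q_1,\dots,Q_n$, with Lebesgue number $\ell$. Let $K=\bigcup_i\{i\eta\}\times\overline{Q_i}$, where $n\eta$ is much smaller than $\ell$ and $c$. This set is $\delta$-fine. While a curve crosses $\{0\leq x_1\leq n\eta\}$, its coordinate $x'$ stays in a single cube $Q_i$. So the curve meets $K$.

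\medskip\noindent\emph{Step 3: a controlling set with $\delta$-fine closure.}
Let $K$ be a $\delta$-fine barrier for the drift curves, and let $K^+$ be a $\delta$-fine neighborhood of $K$. Exhaust $S^*\M\setminus S\Sigma$ by compact sets $F_n$. Let $K_n$ be a barrier for the orbits issued from $F_n$, so fine that $K^+\cup K_n$ is $\delta$-fine. Let $Z_n'$ be the interior of a $\delta$-fine neighborhood of $K^+\cup K_n$ with smooth boundary.

If no $Z_n'$ is controlling, there are stationary states of mass one vanishing over $Z_n'$, hence on $F_n$ by Proposition~\ref{p:prop}(a). A weak limit is carried by $S\Sigma$ and vanishes over the interior of $K^+$. This contradicts Proposition~\ref{p:prop}(b) and the choice of $K$. So some $Z'=Z'_n$ is controlling.

\medskip\noindent\emph{Step 4: conclusion.}
Take a $\delta$-fine neighborhood of $\overline{Z'}$ with smooth boundary. For small $\delta$, each component of its boundary bounds a compact region in a small coordinate ball, and these regions are nested or disjoint. Let $Z$ be their union. It is $C\delta$-fine, it contains $\overline{Z'}$ in its interior, and each of its components has a connected boundary. Its complement $\Omega$ is therefore connected, since a path can be rerouted along these boundaries. For small $\delta$, the set $\Omega$ meets $\omega$. Let $\Omega'$ be the complement of a $C\delta$-fine neighborhood of $Z$. It is controlling by Step 1. \qed

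\subsection{From geometric control to arbitrary damping: Proof of Theorem~\ref{t:random}}

Let $(e_n)$ be a real orthonormal eigenbasis of the auxiliary Laplace--Beltrami operator, with eigenvalues $\kappa_n^2$, and let $\Pi_\Theta$ be the projector on the modes $\kappa_n\leq\Theta$. Take $Z,Z',\Omega,\Omega'$ from Proposition~\ref{p:two}. Let $\beta\geq0$ be smooth, supported in $Z$ and equal to $1$ on $Z'$. Fix successively
$$s_1=r+d+1,\quad N_0=2s_1+3d+1,\quad n_0=2N_0+5d+5,\quad r_2=2n_0+d+2,\quad s_2=r_2+d+1 .$$
With independent standard Gaussian variables $\zeta_n,\zeta'_n$, let $\PP$ be the law of
$$V=V_1+V_2,\qquad V_1=\beta\sum_n\langle\kappa_n\rangle^{-s_1}\zeta_ne_n,\qquad V_2=\sum_n\langle\kappa_n\rangle^{-s_2}\zeta_n'e_n .$$
By Weyl's law and Sobolev embedding, $V_1\in C^r$ and $V_2\in C^{r_2}$ almost surely. The support of $\PP$ is all of $C^r$, since the $e_n$ span a dense subspace. It suffices to work, for each $R$, on the event
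$$\mathcal K=\{\|V\|_{C^r}\leq R,\ \|V_2\|_{C^{r_2}}\leq R\}.$$
Constants may depend on $R$, but exponents will not.

Let $E_0<E_1\leq\cdots$ be the eigenvalues of $\LL+V$, with real orthonormal eigenfunctions $\varphi_j$. The ground state is simple and positive by the strong maximum principle \cite{Bo69}. Let $\Lambda$ be large. By \eqref{e:sub}, any $u$ in the span of the $\varphi_j$ with $E_j\leq3\Lambda$ satisfies
\begin{equation}\label{e:reg}
\|u\|_{H^i}\leq C\Lambda^i\|u\|\quad(0\leq i\leq r),\qquad\|u\|_\infty\leq C\Lambda^d\|u\| .
\end{equation}
In particular there are at most $C\Lambda^d$ such eigenvalues. By Proposition~\ref{p:res}, uniformly on $\mathcal K$, every normalized eigenfunction with a large eigenvalue satisfies
\begin{equation}\label{e:seen}
\|\varphi\|_{Z'}\geq c,\qquad\|\varphi\|_{\Omega'}\geq c .
\end{equation}
We use twice the following elementary fact.
\begin{itemize}
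\item[(G)] Partition $\R$ into intervals of length $\ell$. The suprema over these intervals of a Gaussian density with standard deviation at least $\ell$ have sum at most $3/\ell$.
\end{itemize}

\begin{lemma}[Level spacing]\label{l:gap}
Let $\gamma=\Lambda^{-N_0}$. The probability that $\mathcal K$ holds and that two eigenvalues in $[\Lambda-1,2\Lambda+1]$, counted with multiplicity, are within $\gamma$ of each other is at most $C/\Lambda$. Almost surely, all eigenvalues are simple.
\end{lemma}

\begin{proof}
For $y\in\M$ and $\Theta\geq1$, set $k_y=\beta\sum_{\kappa_n\leq\Theta}e_n(y)e_n$. For real $u$ as in \eqref{e:reg}, we have $\int k_yu^2ds=\Pi_\Theta(\beta u^2)(y)$ and $\|\beta u^2\|_{H^r}\leq C\Lambda^{r+d}\|u\|^2$. Hence
\begin{equation}\label{e:rank}
\Big|\int k_yu^2ds-\beta(y)u(y)^2\Big|\leq\eps\|u\|^2,\qquad\eps=C\Theta^{d-r}\Lambda^{r+d}.
\end{equation}
Changing $V$ into $V+tk_y$ translates $(\zeta_n)$ by $t$ times a vector of length at most $1/\ell:=C\Theta^{s_1+d}$. Conditionally on such a line, $t$ is Gaussian with standard deviation at least $\ell$. Also $\|\ell k_y\|_\infty\leq C$.

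Fix $j$, and let $\mathcal B$ be the part of $\mathcal K$ on which $E_{j+1}\leq2\Lambda+1$ and $E_{j+1}-E_j\leq\gamma$. Suppose that two points $t_1<t_2\leq t_1+\ell$ of a line belong to $\mathcal B$. On the segment between them, $\mathcal K$ holds by convexity, and $E_j\leq3\Lambda$. In the span of $\varphi_0,\dots,\varphi_{j+1}$ at $t_1$, the functions vanishing at $y$ form a space of dimension at least $j+1$. By the min-max principle and \eqref{e:rank},
$$E_j(t_2)\leq E_{j+1}(t_1)+\ell\eps\leq E_j(t_1)+\gamma+\ell\eps .$$

Let $\varrho_j(y)$ be the mean of $\varphi(y)^2$ over an orthonormal basis of the eigenspace of $E_j$. By analytic perturbation theory, for almost every $t$ the derivative $E_j'(t)$ equals $\int k_y\varphi^2ds$ for every normalized $\varphi$ in this eigenspace. So $E_j'\geq\beta(y)\varrho_j(y)-\eps$, and
$\int_{t_1}^{t_2}\beta(y)\varrho_j(y)\,dt\leq\gamma+2\ell\eps$.
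Using (G) and integrating in $y$, we obtain
\begin{equation}\label{e:gap}
\mathbb E\Big[\mathbf 1_{\mathcal B}\int\beta\varrho_j\,ds\Big]\leq C\big(\gamma\,\Theta^{s_1+d}+\Theta^{d-r}\Lambda^{r+d}\big).
\end{equation}
When $E_j\geq\Lambda-1$, the inner integral is bounded below by \eqref{e:seen}. Take $\Theta=\Lambda^2$ and sum over the $O(\Lambda^d)$ possible indices $j$. Since $r\geq4d+1$, this gives the first assertion.

The proof of \eqref{e:gap} works for any $\gamma\geq0$. It also works with the variables $\zeta'_n$, with $\beta$ replaced by $1$ and $s_1$ by $s_2$. Taking $\gamma=0$ and letting $\Theta\to\infty$ gives the second assertion.
\end{proof}

\begin{lemma}[Waves with both ends in a given set]\label{l:beam}
There are open sets $U_0=\omega\cap\Omega$ and $U_l=U_{l-1}\cup O_l\subset\Omega$, $1\leq l\leq L$, with $U_L\supset\Omega'$ and the following property. On $\mathcal K$, for each $l$ and all large $\lambda$, there is $w$ supported in $\Omega$ such that $|w|\geq1$ on $O_l$ and
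$$(\LL+V-\lambda^2)w=f+e,\qquad\supp f\subset U_{l-1},\quad\|f\|_{H^{d+1}}\leq C\lambda^{d+2},\quad\|e\|_{H^d}\leq C\lambda^{d+1-n_0}.$$
\end{lemma}

\begin{proof}
Let $U\subsetneq\Omega$ be open and nonempty. There are $x_0\in\Omega\setminus U$ and a smooth function $\psi$ with $\psi(x_0)=0$, $X\psi(x_0)\neq0$, and $\{\psi<0\}\subset U$ near $x_0$. Otherwise all the $X_i$ would be orthogonal to the exterior normals of $\Omega\setminus U$. This set would then be invariant under their flows in $\Omega$ by \cite[Th\'eor\`eme~2.1]{Bo69}, contrary to Chow's theorem on the connected set $\Omega$.

Pick $\eta\in\Sigma$ over $x_0$. By fatness, $\ran J(\eta)=h(T^*_{x_0}\M)$, a space which contains $X\psi(x_0)$. So $z=J(\eta)X\psi(x_0)$ is nonzero, and there is $\xi_0$ with $h(x_0,\xi_0)=-z/|z|$. Along the orbit of $H_{p/2}$ through $(x_0,\xi_0+\sigma\eta)$, we have at time zero
$$\dot\psi=h\cdot X\psi=0,\qquad\ddot\psi=\sum_{i,j}h_jJ_{ji}X_i\psi+\sum_{i,j}h_ih_jX_jX_i\psi=-\sigma|z|+O(1).$$
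Fix $\sigma$ so large that $\ddot\psi<0$. This geodesic passes through $x_0$, and lies in $U$ at all small nonzero times.

Solve $p(x,d\phi)=1$ near $x_0$, with $d\phi(x_0)=\xi_0+\sigma\eta$. The geodesic is an integral curve of $Y=\sum(X_i\phi)X_i$. Choose a short, thin flow tube of $Y$ around it, relatively compact in $\Omega$, whose two end portions are relatively compact in $U$. With $\mathcal T=2Y-\LL\phi$, we have
$$e^{-i\lambda\phi}(\LL+V-\lambda^2)e^{i\lambda\phi}=-i\lambda\mathcal T+\LL+V .$$
Solve $\mathcal Ta_0=0$ and $i\mathcal Ta_{j+1}=(\LL+V)a_j$ along the tube. On the cross-section through $x_0$, we prescribe a compactly supported $a_0$ with $a_0(x_0)=2$, and $a_j=0$ for $j\geq1$. Since $V=V_2$ on $\Omega$, the $a_j$ are bounded in $C^{r_2-2j}$. Let $\chi$ be a cutoff in the flow parameter, equal to $1$ between the two end portions, and set
$$w=\chi e^{i\lambda\phi}\sum_{j<n_0}\lambda^{-j}a_j,\qquad e=\lambda^{1-n_0}\chi e^{i\lambda\phi}(\LL+V)a_{n_0-1}.$$
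The remaining term $f$ comes from $[\LL,\chi]$ and is supported in the end portions. The required bounds follow, and $|w|\geq1$ on a fixed neighborhood $O\subset\Omega$ of $x_0$.

Now let $U$ be the union of all the sets obtained from $U_0$ by adding finitely many neighborhoods $O$ in succession, each carrying a tube whose ends lie in the preceding set. If $U\neq\Omega$, the construction applies to $U$. The ends of the new tube are covered by finitely many of these sets, so $x_0\in U$, a contradiction. Hence $U=\Omega$, and finitely many steps cover $\overline{\Omega'}$.
\end{proof}

\begin{lemma}[One step towards $\omega$]\label{l:step}
For every $n_1$ there is $n_2$ such that, for all $j,l$ and all large $\Lambda$, the following event $\mathcal B$ has probability at most $\Lambda^{-d-1}$: $\mathcal K$ holds, $E_j\in[\Lambda,2\Lambda]$ is at distance at least $\gamma$ from the other eigenvalues, and
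$$\|\varphi_j\|_{O_l}\geq\Lambda^{-n_1},\qquad\|\varphi_j\|_{U_{l-1}}\leq\Lambda^{-n_2}.$$
\end{lemma}

\begin{proof}
The exponents $N_1,N_2,N_3$ below depend on $n_1$, but not on $n_2$. Fix a point of $\mathcal B$ and write $\varphi=\varphi_j$. Let $G$ be the inverse of $\LL+V-E_j$ on $\varphi^\perp$, extended by $G\varphi=0$. By \eqref{e:sub} and \eqref{e:reg}, its norm on $H^i$ is at most $C\Lambda^i/\gamma$ for $i\leq d+1$. Take $w,f,e$ from Lemma~\ref{l:beam} with $\lambda^2=E_j$. By the choice of $n_0$,
$$Gf=w-\langle w,\varphi\rangle\varphi-Ge,\qquad\|Ge\|_\infty\leq C\Lambda^{d+N_0}\|e\|_{H^d}\leq\Lambda^{-d-1}.$$

If $|\langle w,\varphi\rangle|\,\|\varphi\|_\infty\leq\frac14$, then $|Gf|\geq\frac12$ on $O_l$. If not, then $|\langle w,\varphi\rangle|\geq c\Lambda^{-d}$. By \eqref{e:seen}, there is a point of $Z'$ where $|\varphi|\geq c$; since $w$ vanishes there, $|Gf|\geq c\Lambda^{-d}$ at that point. In both cases, $F=\varphi\,Gf$ satisfies
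$$\|F\|_\infty\geq\Lambda^{-N_1},\qquad\|F\|_{H^{d+1}}\leq\Lambda^{N_1}.$$
With $\Theta=\Lambda^{2N_1+1}$, this implies $\|\Pi_\Theta F\|_\infty\geq\frac12\Lambda^{-N_1}$. Hence, for some $n$ with $\kappa_n\leq\Theta$, the function $k=\langle\kappa_n\rangle^{-s_2}e_n$ satisfies
$|\int kF\,ds|\geq\Lambda^{-N_2}$.

Translate $\zeta'_n$ by $t$, so that $V$ becomes $V+tk$. For $|t|\leq c\gamma$, the $j$th eigenvalue remains simple. Its normalized eigenfunction satisfies $\varphi'(0)=-G(k\varphi)$ and $\|\varphi''(t)\|\leq C\gamma^{-2}$. Keep $f$ fixed and set $\Phi(t)=\int\varphi(t)f\,ds$. Then $\Phi'(0)=-\int kF\,ds$, so for $N_3$ large enough,
$$|\Phi(t)-\Phi(0)|\geq\tfrac12\Lambda^{-N_2}|t|\qquad\text{for }|t|\leq\ell:=\Lambda^{-N_3}.$$
Since $f$ is supported in $U_{l-1}$, we have $|\Phi(t)|\leq C\Lambda^{d+2-n_2}$ whenever the translated point lies in $\mathcal B$. The set of such $t\in[-\ell,\ell]$ thus has length at most $\eta:=C\Lambda^{N_2+d+2-n_2}$.

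Let $\mathcal B_n$ be the measurable set of points of $\mathcal B$ having this last property in the direction $\zeta'_n$. On a line in that direction, an interval of length $\ell$ meets $\mathcal B_n$ in a set of length at most $\eta$. By (G), the probability of $\mathcal B_n$ is at most $3\eta/\ell$. We have shown that $\mathcal B$ is covered by $O(\Theta^d)$ sets $\mathcal B_n$. It remains to take $n_2$ large.
\end{proof}

\begin{lemma}[Low frequencies]\label{l:low}
Almost surely, no $\varphi_j$ vanishes on $\omega$.
\end{lemma}

\begin{proof}
Fix $j\geq1$. The function $V\mapsto\|\varphi_j\|^2_\omega$ is real-analytic on the open subset of $C^r$ where $E_j$ is simple, which has full measure. Suppose first that it vanishes identically on no ball. Then each of its zeros is isolated on a line directed by a finite rational combination of the $e_n$. By Fubini's theorem, its zero set has probability zero.

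It remains to exclude that $\varphi_j$ vanishes on $\omega$ for all $V$ in a ball. In that case, let $U\supset\omega$ be the largest open set on which all these eigenfunctions vanish. For each open set meeting $\M\setminus U$, the potentials in the ball for which $\varphi_j$ is not identically zero on that set form an open dense subset, by analyticity. By Baire's theorem, we can fix $V$ in the ball with $\supp\varphi_j=\M\setminus U$.

Differentiating in $V$ gives $G(k\varphi_j)=0$ on $U$ for all $k\in C^r$, with $G$ as above. By symmetry, $\varphi_j\,Gf=0$ for $f\in C_c^\infty(U)$, so the continuous function $Gf$ vanishes on $\M\setminus U$. The selfadjoint operator $G$ thus preserves $L^2(U)$ and commutes with $\mathbf 1_U$. But $\varphi_0$ spans an eigenspace of $G$, so $\mathbf 1_U\varphi_0$ is a multiple of $\varphi_0$. This is impossible, because $\varphi_0>0$ and both $U$ and its complement have positive measure.
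\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t:random}]
By \eqref{e:seen}, $\|\varphi_j\|_{U_L}\geq c$ for large $j$. A polynomial lower bound on $U_l=U_{l-1}\cup O_l$ gives one on $U_{l-1}$ or on $O_l$. In the second case, Lemma~\ref{l:step} gives one on $U_{l-1}$ outside an exceptional event. Iterate from $l=L$ down to $l=1$. The exceptional events for all $O(\Lambda^d)$ indices $j$, together with that of Lemma~\ref{l:gap}, have total probability $O(1/\Lambda)$. Apply the Borel--Cantelli lemma to dyadic $\Lambda$, and let $R\to\infty$. We obtain an exponent $N'$ such that almost surely, for all large $j$,
$$\min_{i\neq j}|E_i-E_j|\geq E_j^{-N_0},\qquad\|\varphi_j\|_\omega\geq E_j^{-N'}.$$

Estimate \eqref{e:hautus} is immediate if $\lambda^2$ is at distance at least $1$ from the spectrum. Otherwise, let $E_j$ be the nearest eigenvalue, and write $u=c\varphi_j+u^\perp$. Then
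$$\|u^\perp\|\leq2E_j^{N_0}\|(\LL+V-\lambda^2)u\|,\qquad|c|\leq E_j^{N'}\big(\|u\|_\omega+\|u^\perp\|\big).$$
With Lemmas~\ref{l:gap} and~\ref{l:low}, this proves the first item for $N=2N_0+2N'$.

Division by $\varphi_0$ conjugates $\LL+V-E_0$ unitarily to the operator $\sum X_i^*X_i$ associated with $\varphi_0^2ds$. That operator therefore satisfies \eqref{e:hautus} without potential. Let $\mathcal P(\lambda)$ be its damped version. From $\lambda\|\sqrt b\,u\|^2\leq\|\mathcal P(\lambda)u\|\,\|u\|$ we deduce
$$\|u\|\leq C\lambda^N\Big(\|\mathcal P(\lambda)u\|+\lambda^{1/2}\|\mathcal P(\lambda)u\|^{1/2}\|u\|^{1/2}\Big).$$
Hence $\|\mathcal P(\lambda)^{-1}\|\leq C\lambda^{2N+1}$, and the abstract implication \eqref{e:BT} gives the second item. Finally, by \eqref{e:sub}, $\varphi_0$ tends to a constant in $H^r\subset C^{r-d}$ as $V\to0$ in $C^r$. Since $\PP$ has full support and constant factors in the density do not matter, the last assertion follows.
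\end{proof}

\subsection{Lower bounds: Proof of Theorems~\ref{t:wave}.2 and~\ref{t:schro}.2}

Let $K$ be closed, and let $\rho(s)$, $0\leq s\leq T$, be an orbit of $H^\Sigma_\tau$ that avoids $K$, normalized by $\tau=1$. Write $\rho(0)=(0,\xi_0)$ in local coordinates. The linear forms $dh_i(\rho(0))$ have Poisson brackets $J_{ij}$. In suitable linear symplectic coordinates, the sum of their squares is therefore $\sum_j\sigma_j(y_j^2+\eta_j^2)$, where $\pm i\sigma_j$ are the nonzero eigenvalues of $J$. Its Weyl quantization has a Schwartz eigenfunction $\psi$ with eigenvalue $\sum\sigma_j=\tau=1$. Let
$$w^0=\lambda^{d/2-1}e^{i\lambda^2x\cdot\xi_0}\psi(\lambda x),$$
cut off near $0$ and outside $K$, with $\psi$ normalized so that $\lambda\|w^0\|\to1$. Taylor expansion at $\rho(0)$ gives, as $\lambda\to\infty$,
\begin{equation}\label{e:coh}
\|(\LL-\lambda^2)w^0\|=O(1),\qquad\|Xw^0\|\to1,\qquad\langle Aw^0,w^0\rangle\to a(\rho(0)).
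\end{equation}

\begin{lemma}\label{l:stay}
Along a sequence $\lambda\to\infty$, let $w\in C([0,T];\HH^1)$ satisfy $w(0)=w^0$, $\sup_s\|w\|\to0$ and $\sup_s\|Xw\|\leq1+o(1)$. Assume that, for admissible $a(s)$ quantized with kernels supported away from $K$,
\begin{equation}\label{e:approx}
\big[\langle Aw,w\rangle\big]_0^s=\int_0^s\big(\langle(\partial_sA)w,w\rangle+\mathcal C_A(w)\big)ds'+o(1)\qquad\text{uniformly in }s .
\end{equation}
Then the measure $\mm$ of Lemma~\ref{l:meas} has time marginal $ds'$ on $(0,T)$, and it vanishes over a neighborhood of $K$.
\end{lemma}

\begin{proof}
By \eqref{e:approx}, property (T2) holds over $\M\setminus K$. By Lemma~\ref{l:alg}, we can write there $S=\frac12|J|\nu+S'$ with $S'\geq0$.

Let $\chi_0$ be a symbol of degree zero on $\Sigma$, with $0\leq\chi_0\leq1$ and $\chi_0(\rho(0))=1$. Transport it by $H_\tau^\Sigma$ to obtain $\chi_s$. If the support of $\chi_0$ is small, all the $\chi_s$ vanish over a fixed neighborhood of $K$. Let $a(s)$ be an admissible extension of $\tau\chi_s$ that also vanishes near $K$. By \eqref{e:approx} and \eqref{e:coh}, a subsequence of $\langle Aw,w\rangle$ converges uniformly to a Lipschitz function $\Phi$ with $\Phi(0)=1$. This function is the density of the time marginal of $\tau\chi_s\nu$.

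On $\Sigma$, we have $\partial_sa+2\tr(B^a|J|/2)=\partial_sa+H^\Sigma_\tau a=0$. So $\Phi'$ is the density of the time marginal of $2\tr(B^aS')$. Over $\M\setminus K$, we have $\tr S'=\mm-\tau\nu$, and the time marginal of $\mm$ has density at most $1$. Therefore $|\Phi'|\leq C(1-\Phi)$, and Gronwall's lemma gives $\Phi\equiv1$. Since $\tau\chi_s\nu\leq\mm$, these two measures are equal, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:schro}.2]
Apply Lemma~\ref{l:stay} with $K=\overline\omega$ and $w=e^{-is\LL}w^0$, on a time interval slightly longer than the observation time. The solutions $u=(1+\LL)^{1/2}w$ have norms tending to $1$ and tend weakly to zero. By \eqref{e:uw}, they tend to zero in $L^2(I\times\omega)$ for every compact subinterval $I$ of the interior. After a translation in time and a projection on the given subspace, they contradict \eqref{e:obs}.
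\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wave}.2]
Let $K=\supp b$, and let $u$ solve \eqref{e:wave} with $U_0=(w^0,-i\lambda w^0)$. By \eqref{e:coh},
$$\En(u(0))\to1,\qquad\|\A U_0\|_\HH\sim\sqrt2\,\lambda,\qquad\|(\A+i\lambda)U_0\|_\HH=O(1).$$
Since the semigroup is bounded, $z=\partial_tu+i\lambda u$ satisfies $\|z\|_{\HH^1}+\|\partial_tz\|=O(1)$, uniformly in $t$. Consequently $\|u\|=O(1/\lambda)$ and $\LL u=i\lambda\partial_tu+O_{L^2}(1)$. Pairing $\LL u$ with $u=(z-\partial_tu)/(i\lambda)$ gives $\|Xu\|^2=\|\partial_tu\|^2+O(1/\lambda)$. Thus
\begin{equation}\label{e:equi}
\|Xu(t)\|^2=\En(u(t))+O(1/\lambda)\leq1+o(1).
\end{equation}

For a time-independent $A$ with $bA=0$, the equation and \eqref{e:sub} give
$$\frac d{dt}\im\langle Au,\partial_tu\rangle=\tfrac12\,\mathcal C_A(u),\qquad\im\langle Au,\partial_tu\rangle=\lambda\langle Au,u\rangle+O(1).$$
The second identity also applies to $\partial_sA$ when $A$ depends on $s=t/(2\lambda)$. So $w(s)=u(2\lambda s)$ satisfies \eqref{e:approx}. By Lemma~\ref{l:stay}, \eqref{e:equi} and the monotonicity of the energy, $\En(u(2\lambda s))\to1$ for each $s\in(0,T)$. This holds along a subsequence of any sequence $\lambda\to\infty$, hence as $\lambda\to\infty$. The assumed decay then forces $\liminf_{t\to\infty}tf(t)\geq\sqrt2\,s$. Finally, $s$ can be taken arbitrarily close to $T_0(K)$.
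\end{proof}

\end{document}
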